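\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Div}{div}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\oG}{\overline{\Gamma}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp fully nonlinear Sobolev inequalities on the CR sphere}
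\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{CR sphere; $\sigma_k$-curvature; sharp Sobolev inequality; hyperbolic polynomial; fully nonlinear PDE}

\begin{abstract}
For $1\leq k\leq n$ we construct a variational $\sigma_k$-curvature of contact forms on the CR sphere $S^{2n+1}$. It is a hyperbolic polynomial of degree $k$ in the Webster Ricci curvature and the torsion. For all $0\leq l<k\leq n$ we prove the sharp Sobolev inequality between the total $\sigma_k$- and $\sigma_l$-curvatures of contact forms with $\sigma_1,\dotsc,\sigma_{k-1}\geq0$, and we classify the extremals. The case $k=1$ is the Jerison--Lee inequality. The proof is a version of the Frank--Lieb argument which does not require the existence of a minimizer.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The basic sharp inequality of CR geometry is due to Jerison and Lee~\cite{JL}. Let $\theta_0=\frac i2(\bar\partial-\partial)|\zeta|^2$ be the usual contact form on $S^{2n+1}\subset\mathbb C^{n+1}$. For $\theta=e^u\theta_0$, let $R^\theta$ be the Webster scalar curvature, and let $\dvol_\theta$ be $\theta\wedge d\theta^n$ divided by $\int\theta_0\wedge d\theta_0^n$. Their theorem states that
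\begin{equation}
\label{eqn:JL}
\frac1{n(n+1)}\int_{S^{2n+1}}R^\theta\dvol_\theta\geq\Vol_\theta(S^{2n+1})^{\frac n{n+1}} .
\end{equation}
Equality holds exactly when $\theta$ is \emph{standard}, meaning a constant multiple of the pullback of $\theta_0$ by a CR automorphism. In terms of $f=e^{nu/2}$ and its horizontal gradient, \eqref{eqn:JL} reads
\[ \int\Bigl(\frac1{n^2}|\nabla f|^2+f^2\Bigr)\dvol_{\theta_0}\geq\Bigl(\int f^{\frac{2n+2}n}\dvol_{\theta_0}\Bigr)^{\frac n{n+1}} . \]
Frank and Lieb~\cite{FL1} extended this to the CR covariant operators of all subcritical orders, and Branson, Fontana and Morpurgo~\cite{BFM} treated the critical order. Simpler proofs are given in~\cite{HW,Yan}. In all of these results the energy is the quadratic form of a linear operator.

In conformal geometry there is also a fully nonlinear hierarchy, built from Viaclovsky's $\sigma_k$-curvatures~\cite{Via}. Guan and Wang~\cite{GuW} proved sharp inequalities between the total $\sigma_k$- and $\sigma_l$-curvatures of conformal metrics on the sphere with $\sigma_1,\dotsc,\sigma_k>0$. The assumption on $\sigma_k$ was removed by Ge and Wang~\cite{GeW} for $k=2$ in dimensions at least five, and recently by Ge, Wang and Wei~\cite{GWW} in general. These proofs use fully nonlinear flows, whose convergence rests on reflection arguments and the Evans--Krylov theory. Neither tool is available in the required form for CR manifolds.

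The second variation argument of Frank and Lieb~\cite{FL1,FL2} uses no reflections. Case~\cite{Case21} applied it to the $\sigma_2$-curvature on the round sphere. Case and Wang~\cite{CW} applied it to the $\sigma_2$-trace problem on balls of dimension four, five and six, where critical points have since been classified more generally~\cite{ChW,Wu}. The argument in~\cite{CW} classifies local minimizers, so it yields a sharp inequality only if a regular minimizer is known to exist. Case and Wang asked whether their method can be carried over to CR manifolds.

We answer this question for the CR sphere, in all dimensions and all subcritical degrees, and we obtain the inequalities unconditionally. The first task is to find the right curvature. Let $H=\ker\theta_0$, with complex structure $J$. Let $P^\theta$ be the symmetric tensor on $H$ whose $J$-invariant part is the CR Schouten tensor and whose $J$-anti-invariant part is given by the torsion; see Section~\ref{sec:bg}. It is normalized so that $P^{\theta_0}$ is the identity endomorphism $I$.

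\begin{defn}
\label{defn:sigma}
Let $0\leq k\leq n$. For a symmetric endomorphism $B$ of $(\mathbb R^{2n},J)$, let $\sigma_k(B)$ be the coefficient of $t^k$ in
\begin{equation}
\label{eqn:defn}
\int_{-1}^1\det(I+i\rho J+tB)\,\rho^2\,d\rho ,
\end{equation}
multiplied by the constant for which $\sigma_k(I)=1$. The \emph{CR $\sigma_k$-curvature} of $\theta$ is $\sigma_k^\theta:=\sigma_k(P^\theta)$.
\end{defn}

Thus $\sigma_0^\theta=1$ and $\sigma_1^\theta=R^\theta/n(n+1)$. If $E$ is the trace-free Webster Ricci tensor and $A$ is the torsion, then
\begin{equation}
\label{eqn:sigma2}
n(n+1)\,\sigma_2^\theta=\frac{R^2}{n(n+1)}-\frac{2|E|^2}{(n-1)(n+2)}-2|A|^2 .
\end{equation}
Set
\[ \mS_k(\theta):=\int_{S^{2n+1}}\sigma_k^\theta\dvol_\theta,\qquad \mC_k:=\bigl\{\theta=e^u\theta_0 : u\in C^\infty,\ \sigma_j^\theta\geq0\text{ for }1\leq j\leq k\bigr\}. \]
The weight $\rho^2$ in~\eqref{eqn:defn} is chosen to make $\sigma_k^\theta$ variational: we show that
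\[ \frac d{dt}\Big|_{t=0}\mS_k(e^{t\phi}\theta)=(n+1-k)\int_{S^{2n+1}}\phi\,\sigma_k^\theta\dvol_\theta . \]

\begin{thm}
\label{thm:main}
Let $0\leq l<k\leq n$ and let $\theta\in\mC_{k-1}$. Then $\mS_l(\theta)>0$ and
\begin{equation}
\label{eqn:main}
\int_{S^{2n+1}}\sigma_k^\theta\dvol_\theta\geq\Bigl(\int_{S^{2n+1}}\sigma_l^\theta\dvol_\theta\Bigr)^{\frac{n+1-k}{n+1-l}} .
\end{equation}
Equality holds if and only if $\theta$ is standard.
\end{thm}

The condition $k\leq n$ says that $2k$ is less than the homogeneous dimension $2n+2$. So Theorem~\ref{thm:main} is the CR counterpart of the whole Sobolev range of~\cite{GuW,GWW}. We do not treat the critical degree $k=n+1$ or manifolds with boundary. The first new case reads as follows.

\begin{cor}
\label{cor:k2}
Let $n\geq2$. If $\theta=e^u\theta_0$ has nonnegative Webster scalar curvature, then
\[ \int_{S^{2n+1}}\Bigl(\frac{R^2}{n(n+1)}-\frac{2|E|^2}{(n-1)(n+2)}-2|A|^2\Bigr)\dvol_\theta\geq n(n+1)\Vol_\theta(S^{2n+1})^{\frac{n-1}{n+1}}, \]
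with equality if and only if $\theta$ is standard.
\end{cor}

Without the sign assumption the left-hand side can be negative; see Remark~\ref{rk:sign}.

Fully nonlinear CR invariants have been considered before. Li and Monticelli~\cite{LM} characterized the second-order CR invariant equations on the Heisenberg group in terms of what is essentially $P^\theta$. Barbosa, Carneiro and Montenegro~\cite{BCM} studied the elementary symmetric functions of the CR Schouten tensor; their variational results concern contact forms with vanishing Cotton tensor. In a 2018 lecture, Case~\cite{Case18} announced a variational pseudohermitian analogue of $\sigma_2$ and a relation to sharp Sobolev inequalities. We know only the abstract, which gives no formula or statement, and we claim no priority for the invariant~\eqref{eqn:sigma2}. To our knowledge, Theorem~\ref{thm:main} is new for every $k\geq2$.

The proof has two main ingredients. The first is algebraic. Although $\sigma_k$ is an average of mixed determinants and is not a function of the eigenvalues, it is hyperbolic in the sense of G{\aa}rding. We prove this with a semigroup that preserves stable polynomials, in the spirit of the Lee--Yang theory of quantum spins~\cite{SF}, using a theorem of Borcea and Br\"and\'en~\cite{BB}.

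The second ingredient replaces the existence of minimizers. An almost minimizer may lie so close to the boundary of $\mC_k$ that it admits no useful two-sided variations. We move it inward by a distance which is large compared with the square root of its excess energy, and then apply the Frank--Lieb argument. The deformation comes from a penalized obstacle problem, modeled on Berman's approximation of plurisubharmonic envelopes~\cite{Ber}. Its estimates use the transitive symmetry group, as in Bedford--Taylor~\cite{BT}. As in Hang--Wang~\cite{HW}, a subcritical approximation provides the balancing condition.

Section~\ref{sec:bg} fixes conventions. Section~\ref{sec:sigma} proves that $\sigma_k$ is hyperbolic and variational. Section~\ref{sec:nonsharp} gives a non-sharp form of~\eqref{eqn:main}. Section~\ref{sec:spectral} constructs almost minimizers which satisfy a spectral inequality, and Section~\ref{sec:classification} proves Theorem~\ref{thm:main}.

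\section{Background}
\label{sec:bg}

Write $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$, with dual frame $Z_\alpha$. The trace $R$ and the norms in~\eqref{eqn:sigma2} are taken with $h_{\alpha\bar\beta}$. The CR Schouten tensor is $P_{\alpha\bar\beta}=\frac1{n+2}\bigl(R_{\alpha\bar\beta}-\frac R{2n+2}h_{\alpha\bar\beta}\bigr)$. We define the real symmetric tensor $P^\theta$ on $H$ by
\[ P^\theta(Z_\alpha,Z_{\bar\beta})=P_{\alpha\bar\beta},\qquad P^\theta(Z_\alpha,Z_\beta)=iA_{\alpha\beta}, \]
and regard it as an endomorphism using $g_\theta:=\frac12d\theta(\cdot,J\cdot)$. Then $g_{\theta_0}$ is the restriction of the unit round metric, and $P^{\theta_0}=g_{\theta_0}$.

We write $\nabla u$ for the horizontal gradient and $\nabla^2u$ for the symmetric part of the Tanaka--Webster Hessian on $H$. For $\theta_0$, the latter is the restriction to $H$ of the round Hessian $D^2u$. For $\xi\in H$ put
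\[ Q(\xi):=\tfrac14|\xi|^2I-\tfrac12\,\xi\otimes\xi+\tfrac12\,J\xi\otimes J\xi . \]
Under the change $\hat\theta=e^u\theta$ one has~\cite{GG,Lee}
\[ \hat P_{\alpha\bar\beta}=P_{\alpha\bar\beta}-\tfrac12(u_{\alpha\bar\beta}+u_{\bar\beta\alpha})-\tfrac12u^\gamma u_\gamma h_{\alpha\bar\beta},\qquad \hat A_{\alpha\beta}=A_{\alpha\beta}+iu_{\alpha\beta}-iu_\alpha u_\beta . \]
Equivalently, as bilinear forms and with derivatives taken with respect to $\theta$,
\begin{equation}
\label{eqn:law}
P^{e^u\theta}=P^\theta-\nabla^2u-Q(\nabla u).
\end{equation}
The bilinear form $Q(\nabla u)$ does not depend on $\theta$. We use three more standard facts from the same sources. The Tanaka--Webster connection preserves $g_\theta$ and $J$. In horizontal directions, the connections of $\theta$ and $e^u\theta$ on $H$ differ by a tensor which is linear in $\nabla u$. The divergence of a horizontal vector field has integral zero.

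From now on, derivatives and integrals refer to $\theta_0$ unless we say otherwise. In particular $\int1=1$. We identify $u$ with $e^u\theta_0$ and put
\[ m_j:=n+1-j,\qquad w_u:=(1+|\nabla u|^2)^{1/2},\qquad P_u:=I-\nabla^2u-Q(\nabla u). \]
Then $\mS_j(u)=\int e^{m_ju}\sigma_j(P_u)$. Since $Q$ is quadratic,
\begin{equation}
\label{eqn:convex}
P_{su+(1-s)v}=sP_u+(1-s)P_v+s(1-s)Q(\nabla u-\nabla v).
\end{equation}

For each $a$ in the open unit ball of $\mathbb C^{n+1}$ there is an involutive CR automorphism $\Phi_a$ with
\begin{equation}
\label{eqn:mobius}
\Phi_a^\ast\theta_0=e^{\phi_a}\theta_0,\qquad\phi_a(\zeta)=\log\frac{1-|a|^2}{|1-\bar a\cdot\zeta|^2}.
\end{equation}
The map $u\mapsto u_a:=u\circ\Phi_a+\phi_a$ preserves each $\mS_j$ and the sign conditions on the curvatures.

A real homogeneous polynomial $p$ with $p(e)>0$ is \emph{hyperbolic} with respect to $e$ if $t\mapsto p(z+te)$ has only real zeros for every real $z$. Its cone is $\{z:p(z+te)>0\text{ for all }t\geq0\}$. By G{\aa}rding's theorem~\cite{Gar}, this cone is open and convex, $p$ vanishes on its boundary, $\log p$ is concave on it, and the polarization of $p$ is positive when all of its arguments lie in it.

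The letters $c,C$ denote positive constants which depend only on $n$, unless another dependence is stated.

\section{The CR $\sigma_k$-curvatures}
\label{sec:sigma}

Let $\Pi=\frac12(I+iJ)$. The matrices $\Pi$ and $\overline\Pi=\Pi^T$ are complementary Hermitian projections of rank $n$. For a real or complex symmetric matrix $B$ write
\[ F_B(x,y):=\det(B+x\Pi+y\overline\Pi)=\sum_{a,b=0}^n\binom na\binom nb\sigma_{a,b}(B)\,x^{n-a}y^{n-b}. \]
Transposition shows that $F_B(x,y)=F_B(y,x)$. Also $\sigma_{a,b}(I)=1$.

\begin{lem}
\label{lem:formula}
For $1\leq k\leq n$ we have
\begin{gather}
\label{eqn:minors}
\sigma_k=\frac1{2^{k+1}(n+1)}\sum_{a+b=k}\binom ka\bigl[(a-b)^2+2n+2-k\bigr]\sigma_{a,b},\\
\label{eqn:derivative}
\frac d{dt}\sigma_k(B+tI)=k\,\sigma_{k-1}(B+tI).
\end{gather}
Moreover, $\sigma_k(Q(\xi))>0$ for $\xi\neq0$.
\end{lem}

\begin{proof}
We have $I+i\rho J=(1+\rho)\Pi+(1-\rho)\overline\Pi$, and the Beta integral gives
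\[ \int_{-1}^1(1+\rho)^p(1-\rho)^q\rho^2\,d\rho=\frac{2^{p+q+1}\,p!\,q!}{(p+q+3)!}\bigl[(p-q)^2+p+q+2\bigr]. \]
Taking $p=n-a$ and $q=n-b$ gives~\eqref{eqn:minors} up to a positive factor. The factor is fixed by $\sum\binom ka(a-b)^2=2^kk$.

Since $F_{B+tI}(x,y)=F_B(x+t,y+t)$, the derivative of $\sigma_{a,b}$ in the direction $I$ is $a\sigma_{a-1,b}+b\sigma_{a,b-1}$. Inserting this into~\eqref{eqn:minors} and using $(d+1)^2+(d-1)^2=2d^2+2$ gives~\eqref{eqn:derivative}.

If $|\xi|=2$, then $Q(\xi)$ has eigenvalue $-1$ on $\xi$, eigenvalue $3$ on $J\xi$, and eigenvalue $1$ on their orthogonal complement. Hence
\[ F_{Q(\xi)}=(x+1)^n(y+1)^n-4(x+1)^{n-1}(y+1)^{n-1}, \]
and $\sigma_{a,b}(Q(\xi))=1-4ab/n^2$. This is nonnegative if $a+b\leq n$ and positive if $ab=0$.
\end{proof}

With $\mathsf J=P_\alpha{}^\alpha=R/(2n+2)$, the endomorphism $P^\theta$ has
\[ \sigma_{1,0}=\frac{2\mathsf J}n,\qquad\sigma_{2,0}=\frac{4(\mathsf J^2-|P_{\alpha\bar\beta}|^2)}{n(n-1)},\qquad\sigma_{1,1}=\frac{4(\mathsf J^2-|A|^2)}{n^2}. \]
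Together with~\eqref{eqn:minors}, this gives~\eqref{eqn:sigma2}. Note also that $\sigma_1(B)=\frac1{2n}\tr B$.

\subsection{Hyperbolicity}

A complex polynomial is \emph{stable} if it does not vanish when all of its variables lie in the open upper half-plane. We use the following case of~\cite[Theorem~1.1]{BB}. Let $\mathcal T$ be a linear map from the polynomials of degree at most $n$ in each of $x,y$ to $\mathbb C[x,y]$. If $\mathcal T[(x+x')^n(y+y')^n]$ is stable in $(x,y,x',y')$, then $\mathcal T$ maps every stable polynomial to a stable polynomial or to zero.

\begin{prop}
\label{prop:hyperbolic}
If $B$ is a complex symmetric matrix and $\Imag B$ is positive definite, then $\sigma_n(B)\neq0$.
\end{prop}

\begin{proof}
Let $V$ be the space of symmetric polynomials in $x,y$ of degree at most $n$ in each variable. It has the basis
\[ e_{a,b}:=(xy)^a(x+y)^{n-a-b},\qquad a,b\geq0,\quad a+b\leq n . \]
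Define $L:=(x+y)\bigl(n\partial_x+n\partial_y-(x+y)\partial_x\partial_y\bigr)$, and define $N$ on $V$ by $Ne_{a,b}=(a+b)e_{a,b}$. With $d=a+b$, differentiation gives
\[ Le_{a,b}=ab\,e_{a-1,b-1}+\bigl(n(n+1)-d(d+1)\bigr)e_{a,b}. \]
So $M:=L-2N-n(n+1)$ acts on $V$ by
\begin{equation}
\label{eqn:M}
Me_{a,b}=ab\,e_{a-1,b-1}-d(d+3)\,e_{a,b}.
\end{equation}

\emph{Step 1: for $\varepsilon>0$, the map $1+\varepsilon L$ sends stable polynomials to stable polynomials or zero.} It sends $(x+x')^n(y+y')^n$ to $(x+x')^{n-1}(y+y')^{n-1}p$, where
\[ p=(x+x')(y+y')+\varepsilon n^2(x+y)(x'+y') . \]
The real quadratic form $p$ is positive on the open positive orthant, and it is nonpositive on the hyperplane $x+y+x'+y'=0$. Suppose $p(\xi+i\eta)=0$ with $\eta$ in the open orthant. Then $p(\xi)=p(\eta)>0$, and $\xi,\eta$ are $p$-orthogonal. They therefore span a plane on which $p$ is positive definite. This plane meets the hyperplane nontrivially, a contradiction. So $p$ is stable, and the quoted theorem applies.

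\emph{Step 2: for $t\geq0$, the map $e^{-tN}$ preserves stability in $V$.} Let $\lambda=e^t$. Then $(e^{-tN}F)(x,y)=\lambda^{-n}F(\tilde x,\tilde y)$, where $\tilde x,\tilde y$ are the roots of $z^2-\lambda(x+y)z+xy$. Let $x,y$ lie in the upper half-plane. A real root $z$ would be nonzero and would satisfy
\[ \frac{x-z}{x+z}\cdot\frac{y-z}{y+z}=\frac{\lambda-1}{\lambda+1}\geq0 . \]
This is impossible, since the imaginary parts of the two factors are nonzero and have the same sign. By continuity from $\lambda=1$, both roots lie in the upper half-plane.

\emph{Step 3: the limit $t\to\infty$.} We have
\[ e^{t(L-2N)}=\lim_{j\to\infty}\bigl[(1+tL/j)\,e^{-2tN/j}\bigr]^j . \]
By Steps 1 and 2 and Hurwitz's theorem, the invertible map $e^{tM}$ preserves stability in $V$ for $t\geq0$. Define
\[ \Lambda(F):=\int_{-1}^1F^{[n]}(1+\rho,1-\rho)\,\rho^2\,d\rho, \]
where $F^{[n]}$ is the homogeneous part of $F$ of degree $n$. Then $\Lambda(e_{a,b})=0$ for $a\neq b$, and
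\[ \Lambda(e_{a,a})=2^{n-2a}\int_{-1}^1(1-\rho^2)^a\rho^2\,d\rho=\frac a{2(2a+3)}\Lambda(e_{a-1,a-1})\qquad(a\geq1). \]
Hence $\Lambda\circ M=0$. By~\eqref{eqn:M}, $M$ is triangular, zero is a simple eigenvalue, and all other eigenvalues are negative. It follows that
\[ \lim_{t\to\infty}e^{tM}F=\frac{\Lambda(F)}{\Lambda(e_{0,0})}(x+y)^n . \]

If $\Imag B>0$ and $\Imag x,\Imag y>0$, then $\Imag\bigl(\bar z^T(B+x\Pi+y\overline\Pi)z\bigr)>0$ for all $z\neq0$. So $F_B\in V$ is stable. Thus the polynomials $B\mapsto(e^{tM}F_B)(i,i)$ have no zeros in the domain $\{\Imag B>0\}$. As $t\to\infty$ they converge locally uniformly to a nonzero multiple of $\Lambda(F_B)$, which is a positive multiple of $\sigma_n(B)$. Since $\sigma_n(iI)\neq0$, Hurwitz's theorem gives the conclusion.
\end{proof}

Let $\Gamma_j$ be the set of real symmetric $B$ with $\sigma_1(B),\dotsc,\sigma_j(B)>0$. Denote the polarization of $\sigma_j$ by $\sigma_j(B_1,\dotsc,B_j)$. Define the symmetric \emph{Newton tensor} $T_{j-1}(B)$ by
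\[ \lp T_{j-1}(B),B'\rp=\frac d{dt}\Big|_{t=0}\sigma_j(B+tB'), \]
so that $T_{-1}=0$. We have $\lp T_{j-1}(B),B\rp=j\sigma_j(B)$ and $\tr T_{j-1}=j\sigma_{j-1}$.

\begin{cor}
\label{cor:cones}
Let $1\leq j\leq n$. Then $\sigma_j$ is hyperbolic with respect to $I$, with cone $\Gamma_j$. The closure $\oG_j=\{\sigma_1,\dotsc,\sigma_j\geq0\}$ contains all nonnegative matrices and all $Q(\xi)-c|\xi|^2I$. If $B\in\oG_j$, then $T_{j-1}(B)\geq0$, and
\begin{gather}
\label{eqn:TQ}
c|\xi|^2\sigma_{j-1}(B)\leq\lp T_{j-1}(B),Q(\xi)\rp\leq C|\xi|^2\sigma_{j-1}(B),\\
\label{eqn:mixed}
|\sigma_j(B,\dotsc,B,B_1,\dotsc,B_a)|\leq C\sigma_{j-a}(B)\,|B_1|\dotsm|B_a|
\end{gather}
for all vectors $\xi$ and all real symmetric $B_1,\dotsc,B_a$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:hyperbolic} and homogeneity, $\sigma_n$ is hyperbolic and its cone contains the positive definite matrices. By~\eqref{eqn:derivative} and Rolle's theorem, the same holds for $\sigma_j$. A monic real-rooted polynomial has negative (resp.\ nonpositive) roots if and only if its coefficients are positive (resp.\ nonnegative). This identifies the cone and its closure. Lemma~\ref{lem:formula} and compactness give the claim about $Q$.

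By~\eqref{eqn:derivative}, inserting $I$ into one slot of the polarization of $\sigma_j$ gives the polarization of $\sigma_{j-1}$. The remaining claims now follow from the nonnegativity of the polarization on $\oG_j$. For~\eqref{eqn:mixed}, split each $B_b$ into its positive and negative parts, both of which are at most $|B_b|I$.
\end{proof}

We will often use, without comment, that on $\oG_j$ the polarization of $\sigma_j$ does not decrease when an element of $\oG_j$ is added to one of its arguments.

\begin{lem}
\label{lem:quotient}
Let $2\leq k\leq n$ and put $q:=\sigma_k/\sigma_{k-1}$ on $\Gamma_{k-1}$.
\begin{enumerate}
\item The set $\Omega:=\{(B,\kappa):B\in\Gamma_{k-1},\ \kappa<q(B)\}$ is an open convex cone. The function $\Psi(B,\kappa):=\log\bigl(\sigma_k(B)-\kappa\sigma_{k-1}(B)\bigr)$ is concave on $\Omega$ and tends to $-\infty$ at $\partial\Omega$. Its partial derivatives satisfy $\Psi_\kappa<0$, $\tr\Psi_B>0$, and $\lp\Psi_B,B'\rp\geq0$ for $B'\in\oG_k$.
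\item If $B\in\Gamma_k$, then $B-tI\in\Gamma_k$ for all $t<q(B)/k$.
\item If $B\in\Gamma_k$, then $q(B)\lp T_{k-2}(B),Q(\xi)\rp\leq(1-c)\lp T_{k-1}(B),Q(\xi)\rp$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f(t)=\sigma_k(B+tI)$. Since $f$ is real-rooted, so is $f-\frac\kappa kf'$. Thus $\sigma_k(B)-\kappa\sigma_{k-1}(B)$ is hyperbolic with respect to $(I,0)$. If $B\notin\Gamma_{k-1}$, then the largest zero $t_1$ of $f'$ is nonnegative and $f(t_1)\leq0$. In that case $(B,\kappa)$ is not in the cone. If $B\in\Gamma_{k-1}$, then on $[0,\infty)$ we have $f'>0$ and $f/f'$ is nondecreasing. In that case $(B,\kappa)$ is in the cone exactly when $\kappa<q(B)$. So the cone is $\Omega$. It contains $\Gamma_k\times\{0\}$, and (1) follows from G{\aa}rding's theorem.

For (2), write $f(t)=\prod(t+\lambda_a)$ with $\lambda_a>0$. Then $k/q(B)=\sum\lambda_a^{-1}$, so each $\lambda_a\geq q(B)/k$.

By (1), $q$ is concave. It is also homogeneous of degree one, so $dq_B(Q(\xi))\geq q(Q(\xi))\geq c|\xi|^2$ for $\xi\neq0$. Multiplying by $\sigma_{k-1}(B)$ gives
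\[ \lp T_{k-1}(B)-q(B)T_{k-2}(B),Q(\xi)\rp\geq c|\xi|^2\sigma_{k-1}(B). \]
Now (3) follows from~\eqref{eqn:TQ}.
\end{proof}

\subsection{The variational structure}

\begin{prop}
\label{prop:div}
For every $\theta=e^u\theta_0$ and $1\leq k\leq n$, the tensor $T_{k-1}(P^\theta)$ is divergence-free for the Tanaka--Webster connection of $\theta$.
\end{prop}

\begin{proof}
By unitary invariance it suffices to work at $\zeta_0=(0,\dotsc,0,1)$. For $a=(a',a_{n+1})\in S^{2n+1}\setminus\{\zeta_0\}$, the form $|1-\bar a\cdot\zeta|^{-2}\theta_0$ is a flat Heisenberg contact form near $\zeta_0$. The horizontal gradient of its conformal factor at $\zeta_0$ is determined by $a'/(1-a_{n+1})$, which takes every value in $\mathbb C^n$. After rescaling, we can therefore write $\theta=e^v\theta_{\mathbb H}$ with $\theta_{\mathbb H}$ a Heisenberg form, $v(\zeta_0)=0$ and $\nabla v(\zeta_0)=0$.

Let $X_1,\dotsc,X_{2n}$ be a left-invariant orthonormal frame. Then $[X_a,X_b]=J_{ab}Z$ with $Z$ central. By~\eqref{eqn:law}, at $\zeta_0$ we have $\nabla^\theta_jP^\theta_{ab}=-X_j\bigl(X_aX_bv-\frac12J_{ab}Zv\bigr)$. With $\eta_b:=-X_bZv$, this gives
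\begin{equation}
\label{eqn:codazzi}
\nabla^\theta_jP^\theta_{ab}-\nabla^\theta_aP^\theta_{jb}=J_{ja}\eta_b-\tfrac12J_{ab}\eta_j+\tfrac12J_{jb}\eta_a .
\end{equation}

Put $U=I+i\rho J+tP^\theta$ and let $K$ be its adjugate. For generic $(\rho,t)$ put $G=U^{-1}$, so that $K=(\det U)G$. Then
\[ \frac{\partial K_{pj}}{\partial U_{ab}}=(\det U)(G_{pj}G_{ba}-G_{pa}G_{bj}) \]
is skew in $j,a$. Summing over repeated indices and using~\eqref{eqn:codazzi}, we get
\begin{align*}
(\Div K)_p:=\nabla^\theta_jK_{pj}&=\tfrac t2(\det U)(G_{pj}G_{ba}-G_{pa}G_{bj})(J_{ja}\eta_b-J_{ab}\eta_j)\\
&=\tfrac t2(\det U)\bigl[\bigl(2GJG^T-\tr(GJ)\,G+GJG\bigr)\eta\bigr]_p .
\end{align*}
Now $G^T-G=G(U-U^T)G^T=2i\rho\,GJG^T$, and $\partial_\rho K=i(\det U)\bigl(\tr(GJ)G-GJG\bigr)$. We obtain the polynomial identity
\[ \rho^2\Div K=\frac t{2i}\bigl(\rho K^T-\rho K-\rho^2\partial_\rho K\bigr)\eta . \]
Since $K^T(\rho)=K(-\rho)$, integration gives
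\begin{equation}
\label{eqn:boundary}
\Div\int_{-1}^1K\rho^2\,d\rho=-\frac t{2i}\int_{-1}^1\partial_\rho(\rho^2K)\eta\,d\rho=-\frac t{2i}\bigl(K|_{\rho=1}-K|_{\rho=-1}\bigr)\eta .
\end{equation}
The matrices $I\pm iJ$ have rank $n$, and the entries of $K$ are minors of order $2n-1$. So $K|_{\rho=\pm1}=O(t^{n-1})$, and~\eqref{eqn:boundary} is $O(t^n)$. Finally, $\int K\rho^2\,d\rho$ is symmetric, and by Definition~\ref{defn:sigma} its coefficient of $t^{k-1}$ is a positive multiple of $T_{k-1}(P^\theta)$.
\end{proof}

\begin{cor}
\label{cor:identities}
Let $0\leq j\leq n$ and $u,\phi,\psi\in C^\infty(S^{2n+1})$. With $\sigma_j$ and $T_{j-1}$ evaluated at $P_u$ unless shown otherwise,
\begin{equation}
\label{eqn:linearization}
\frac d{dt}\Big|_{t=0}\int\psi\,e^{m_j(u+t\phi)}\sigma_j(P_{u+t\phi})=\int e^{m_ju}\bigl[m_j\phi\psi\,\sigma_j+T_{j-1}(\nabla\phi,\nabla\psi)\bigr].
\end{equation}
If $j\geq1$, then also
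\begin{equation}
\label{eqn:minkowski}
j\int\psi\,e^{m_ju}(\sigma_j-\sigma_{j-1})=\int e^{m_ju}\bigl[\psi\lp T_{j-1},Q(\nabla u)\rp+T_{j-1}(\nabla u,\nabla\psi)\bigr].
\end{equation}
\end{cor}

\begin{proof}
Let $\theta=e^u\theta_0$. Applying~\eqref{eqn:law} to $e^{t\phi}\theta$ and to $\theta_0=e^{-u}\theta$ gives
\[ \frac d{dt}\Big|_{t=0}P^{e^{t\phi}\theta}=-\nabla_\theta^2\phi,\qquad P^\theta-g_{\theta_0}-Q(\nabla u)=-\nabla^2_\theta u . \]
Pair each identity with $\psi\,T_{j-1}(P^\theta)$ and integrate by parts with respect to $\dvol_\theta$, using Proposition~\ref{prop:div}. Then rewrite the results in terms of $\theta_0$.
\end{proof}

Let $\mC_j^+$ be the set of smooth $u$ with $P_u\in\Gamma_j$ everywhere. By~\eqref{eqn:convex} and Corollary~\ref{cor:cones}, $\mC_j^+$ is convex, and $su\in\mC_j^+$ whenever $u\in\mC_j$ and $0\leq s<1$. When $\mS_j(u)>0$, set
\[ \mL_j(u):=\frac1{m_j}\log\mS_j(u),\qquad d\mu_{j,u}:=\frac{e^{m_ju}\sigma_j(P_u)}{\mS_j(u)}\dvol_{\theta_0}. \]
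Adding a constant to $u$ adds the same constant to $\mL_j(u)$. By~\eqref{eqn:linearization}, the first two variations of $\mL_j$ are $\mL_j'(u)[\phi]=\int\phi\,d\mu_{j,u}$ and
\begin{equation}
\label{eqn:second}
\mL_j''(u)[\phi]=m_j\Bigl(\int\phi^2\,d\mu_{j,u}-\Bigl(\int\phi\,d\mu_{j,u}\Bigr)^2\Bigr)+\frac{\int e^{m_ju}T_{j-1}(\nabla\phi,\nabla\phi)}{\mS_j(u)} .
\end{equation}
For $u\in\mC_j^+$, the measure $\mu_{j,u}$ is a probability measure. Hence $\mL_j$ is convex on $\mC_j^+$. Since $\mL_j(0)=0$,
\begin{equation}
\label{eqn:scaling}
\mL_j(su)\leq s\mL_j(u)\qquad\text{for }u\in\mC_j^+,\ 0\leq s\leq1 .
\end{equation}

\section{A non-sharp fully nonlinear Sobolev inequality}
\label{sec:nonsharp}

Put
\[ W_j(u):=\sigma_j(P_u+w_u^2I)=\sum_{a=0}^j\binom ja\sigma_a(P_u)\,w_u^{2(j-a)} . \]
If $u\in\mC_j^+$ and $j\geq1$, then $\sigma_j(P_u)\leq W_j$ and $w_u^2W_{j-1}\leq W_j$. For $j\geq1$ define
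\[ \mG_j(u):=\int e^{m_ju}\lp T_{j-1}(P_u),Q(\nabla u)\rp,\qquad\mE_j(u):=\int e^{m_ju}|\nabla u|^2W_{j-1}(u). \]
The functional $\mG_j$ is the one which appears in the Frank--Lieb argument. It is nonnegative on $\mC_j^+$, and~\eqref{eqn:minkowski} with $\psi=1$ gives
\begin{equation}
\label{eqn:G}
\mG_j(u)=j\mS_j(u)-j\int e^{m_ju}\sigma_{j-1}(P_u).
\end{equation}

\begin{lem}
\label{lem:coercive}
Let $1\leq j\leq n$ and $u\in\mC_j^+$. Then
\[ c\,\mE_j\leq\mG_j\leq j\mS_j,\qquad\Bigl|\mS_j-\int e^{m_ju}\Bigr|\leq C\mE_j,\qquad\int e^{m_ju}W_j\leq C\mS_j . \]
\end{lem}

\begin{proof}
Write $m=m_j$. The bound $\mG_j\leq j\mS_j$ follows from~\eqref{eqn:G}. For $t\geq0$ put $v=-\log(e^{-u}+t)$ and $r=e^{v-u}\in(0,1]$. Then $\partial_tv=-e^v$, $\nabla v=r\nabla u$, and
\begin{equation}
\label{eqn:Pv}
P_v=rP_u+(1-r)I+r(1-r)\bigl(Q(\nabla u)+\nabla u\otimes\nabla u\bigr)\in\Gamma_j .
\end{equation}
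Write the last integrand in~\eqref{eqn:G} as $e^{-v}\cdot e^{m_{j-1}v}\sigma_{j-1}$ and differentiate using~\eqref{eqn:linearization}. With all curvatures evaluated at $P_v$, this gives
\[ -\frac d{dt}\mG_j(v)=jm\int e^{(m+1)v}(\sigma_j-\sigma_{j-1})+j\int e^{(m+1)v}T_{j-2}(\nabla v,\nabla v). \]
By~\eqref{eqn:minkowski} with $\psi=e^v$ and by~\eqref{eqn:TQ}, the right-hand side is at least $c\int e^{(m+1)v}|\nabla v|^2\sigma_{j-1}$. Integrate over $t\in[0,\infty)$, using $\mG_j(v)\geq0$. At each point we have $e^v\,dt=-dr/r$, so
\[ \mG_j(u)\geq c\int e^{mu}|\nabla u|^2\int_0^1r^{m+1}\sigma_{j-1}(P_v)\,dr, \]
with $P_v$ given by~\eqref{eqn:Pv}. For $\frac14\leq r\leq\frac34$ we have $P_v-c(P_u+w_u^2I)\in\oG_j$, and hence $\sigma_{j-1}(P_v)\geq cW_{j-1}(u)$. This proves $\mG_j\geq c\,\mE_j$.

For $1\leq a\leq j$, apply~\eqref{eqn:minkowski} with index $a$ and $\psi=e^{(a-j)u}$. By~\eqref{eqn:mixed},
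\[ \Bigl|\int e^{mu}\bigl(\sigma_a(P_u)-\sigma_{a-1}(P_u)\bigr)\Bigr|\leq C\int e^{mu}|\nabla u|^2\sigma_{a-1}(P_u)\leq C\mE_j . \]
Thus $\bigl|\mS_j-\int e^{mu}\sigma_a(P_u)\bigr|\leq C\mE_j$ for $0\leq a\leq j$. The case $a=0$ is the second claim. The third follows because $W_j\leq C\sum_{a\leq j}\sigma_a(P_u)+C|\nabla u|^2W_{j-1}$ and $\mE_j\leq C\mS_j$.
\end{proof}

\begin{prop}
\label{prop:nonsharp}
Let $1\leq k\leq n$.
\begin{enumerate}
\item On $\mC_k^+$ we have $\mL_j\leq\mL_k+C$ for $0\leq j\leq k$.
\item If a sequence in $\mC_k^+$ satisfies $\mS_k=1$ and $\mG_k\to0$, then $\mS_j\to1$ for $0\leq j\leq k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u\in\mC_k^+$ and $1\leq j<k$. By~\eqref{eqn:G} and~\eqref{eqn:TQ}, $\mS_j\leq C\int e^{m_ju}w_u^2W_{j-1}$. Since $2m_j=m_{j-1}+m_{j+1}$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:coercive} give
\begin{equation}
\label{eqn:interpolation}
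\mS_j^2\leq C\mS_{j-1}\mS_{j+1},\qquad\mE_j^2\leq C\mS_{j-1}\mE_{j+1}.
\end{equation}
The first inequality says that $m_{j+1}(\mL_j-\mL_{j+1})\leq m_{j-1}(\mL_{j-1}-\mL_j)+C$. Since $\mL_0\leq\mL_1$ by~\eqref{eqn:JL}, (1) follows by induction.

For (2), the $\mS_j$ are bounded by (1), and $\mE_k\to0$ by Lemma~\ref{lem:coercive}. By~\eqref{eqn:interpolation}, $\mE_j\to0$ for $1\leq j\leq k$. Hence $\mS_j=\int e^{m_ju}+o(1)$.

The function $f(p)=\log\int e^{pu}$ is convex, with $f(0)=0$ and $f(m_k)\to0$. So $f\geq-o(1)$ on $[m_k,n+1]$. By~\eqref{eqn:JL} and convexity,
\[ \frac n{n+1}f(n+1)\leq f(n)+o(1)\leq\frac{k-1}kf(n+1)+o(1). \]
Since $k\leq n$, we conclude that $f(n+1)\to0$. Therefore $f\to0$ on $[m_k,n+1]$.
\end{proof}

Let $x_1,\dotsc,x_{2n+2}$ be the real coordinate functions of $\mathbb C^{n+1}$, restricted to the sphere.

\begin{lem}
\label{lem:C3}
Let $1\leq j\leq n$ and $u\in\mC_j^+$. Then $t\mapsto\mL_j(u+tx_a)$ is defined for $|t|\leq c$, and its first three derivatives are bounded there by $C$.
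\end{lem}

\begin{proof}
We have $P_{u+tx_a}=P_u+tB_1+t^2B_2$ with $|B_1|,|B_2|\leq Cw_u$. By~\eqref{eqn:mixed}, for $|t|\leq1$ the first three derivatives of $\mS_j(u+tx_a)$ are bounded by $C\int e^{m_ju}W_j(u)$. This is at most $C\mS_j(u)$ by Lemma~\ref{lem:coercive}.
\end{proof}

\section{A spectral inequality at almost minimizers}
\label{sec:spectral}

For the rest of the paper we fix $2\leq k\leq n$ and write
\[ l=k-1,\qquad m=m_k\geq1,\qquad q=\sigma_k/\sigma_l . \]

\subsection{A deformation into the cone}

The next proposition raises a function until $q(P_v)$ exceeds a prescribed threshold. Up to an arbitrarily small error, the function moves only where $q(P_v)$ does not yet exceed the threshold.

\begin{prop}
\label{prop:lift}
Let $u\in\mC_l^+$, $h\in C^\infty(S^{2n+1})$, $\alpha\geq0$, $0\leq\delta\leq\frac12$ and $\tau>0$. Put $\kappa[v]:=\alpha e^{h-v}+\delta w_v$. There is a smooth path $v_t\in\mC_l^+$, $0\leq t\leq1$, such that $v_0=u$, $\dot v_t\geq0$, $q(P_{v_1})>\kappa[v_1]$, and
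\begin{equation}
\label{eqn:lift}
\int_0^1\!\!\int\dot v_t\,e^{mv_t}\bigl(\sigma_k(P_{v_t})-\kappa[v_t]\,\sigma_l(P_{v_t})\bigr)_+\,dt\leq\tau .
\end{equation}
If $u\in\mC_k^+$, then the path can be taken in $\mC_k^+$.
\end{prop}

\begin{proof}
Choose $\lambda\geq0$ with $q(P_u)>-\lambda$, taking $\lambda=0$ if $u\in\mC_k^+$. Let $\Delta=\tr D^2$ be the full Laplacian of the round sphere. For $\varepsilon>0$ put
\[ B[v]:=P_v-\varepsilon(\Delta v)I,\qquad\kappa_t[v]:=t\kappa[v]-(1-t)\lambda . \]
For small $\varepsilon$, the function $f:=\Psi(B[u],-\lambda)$ is defined and is bounded in $C^2$ independently of $\varepsilon$. For $\beta\geq1$ consider the equation
\begin{equation}
\label{eqn:penalized}
\Psi\bigl(B[v],\kappa_t[v]\bigr)=f-\beta(v-u),\qquad\bigl(B[v],\kappa_t[v]\bigr)\in\Omega .
\end{equation}
At $t=0$ it is solved by $v=u$. In this proof, $C$ may depend on $u,h,\alpha,\lambda$, but not on $t,\beta,\varepsilon$.

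The linearization of~\eqref{eqn:penalized} in $v$ is $L+b+\beta$, where $b=-t\alpha e^{h-v}\Psi_\kappa\geq0$ and
\[ L\phi=-\bigl\lp\Psi_B,\nabla^2\phi+\varepsilon(\Delta\phi)I+dQ_{\nabla v}(\nabla\phi)\bigr\rp+t\delta\,\Psi_\kappa\frac{\lp\nabla v,\nabla\phi\rp}{w_v}. \]
By Lemma~\ref{lem:quotient}, $L$ is elliptic, and $L\phi\geq0$ at a maximum of $\phi$. So the linearization is invertible, and the solution continues as a smooth path $v=v_t$ on a maximal interval. Differentiating in $t$ gives
\begin{equation}
\label{eqn:vdot}
(L+b+\beta)\dot v=-\Psi_\kappa\cdot(\kappa[v]+\lambda)\geq0 .
\end{equation}
Hence $\dot v\geq0$ and $v\geq u$.

\emph{The upper bound.} At a maximum of $v$ we have $B[v]\geq I$ and $w_v=1$. If $\alpha e^{h-v}\geq\frac14$ there, then $v\leq C$. Otherwise $\kappa_t\leq\frac34$, so $\Psi\geq\Psi(I,\frac34)=-\log4$, and~\eqref{eqn:penalized} again gives $v\leq C$.

\emph{Derivative bounds.} Let $K$ be the vector field generated by an element of $\mathfrak u(n+1)$ of norm at most one. Pulling back $v,u,h,f$ by its flow preserves~\eqref{eqn:penalized}. Differentiating once and twice in the flow parameter, at a fixed point of the sphere, gives
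\begin{align*}
(L+b+\beta)Kv&=b\,Kh+\beta\,Ku+Kf,\\
(L+b+\beta)K^2v&\geq b\,K^2h+\beta\,K^2u+K^2f .
\end{align*}
In the second line we dropped three nonpositive terms from the left-hand side. The first is the Hessian term of the concave function $\Psi$. The second is $-2\lp\Psi_B,Q(\nabla Kv)\rp$. The third is $t\Psi_\kappa$ times the Hessian term of $\kappa$, which is a convex function of $(h-v,\nabla v)$.

Since $b\geq0$ and $\beta\geq1$, the maximum principle gives $|Kv|\leq C$ and $K^2v\geq-C$. The group $U(n+1)$ is transitive, and $K^2v=D^2v(K,K)+(D_KK)v$. Therefore $|Dv|\leq C$ and $D^2v\geq-C$. On the other hand, $\sigma_1(B[v])>0$ gives $\frac1{2n}\tr\nabla^2v+\varepsilon\Delta v<1$. Using also $\int\Delta v=0$, we obtain
\begin{equation}
\label{eqn:C2}
|\nabla^2v|+\varepsilon|D^2v|\leq C,\qquad\Delta v\geq-C,\qquad\int|\Delta v|\leq C .
\end{equation}

\emph{Existence.} By~\eqref{eqn:C2}, $(B[v],\kappa_t[v])$ is bounded, and by~\eqref{eqn:penalized}, $\Psi\geq-C\beta$. So $(B[v],\kappa_t[v])$ stays in a compact set $\Omega_\beta\subset\Omega$ which is independent of $t$ and $\varepsilon$. For fixed $\beta$ and $\varepsilon$, the solutions are bounded in $C^2$, and~\eqref{eqn:penalized} is uniformly elliptic and concave in $D^2v$. The Evans--Krylov and Schauder estimates~\cite[Chapters 6 and 17]{GT} then bound all derivatives. Hence the path exists on $[0,1]$. By~\eqref{eqn:vdot}, $0\leq\dot v\leq C_\beta$ with $C_\beta$ independent of $\varepsilon$.

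\emph{Conclusion.} Write
\[ (P_v,\kappa_t)=\bigl(B[v]-C\varepsilon I,\kappa_t\bigr)+\varepsilon(\Delta v+C)(I,0). \]
If $\varepsilon$ is small depending on $\beta$, the first term lies in $\Omega$, and hence so does $(P_v,\kappa_t)$. Thus $v_t\in\mC_l^+$ and $q(P_{v_t})>\kappa_t[v_t]$. This gives every claim except~\eqref{eqn:lift}. Since $\kappa_t\leq\kappa$, equations~\eqref{eqn:penalized} and~\eqref{eqn:C2} give
\[ \bigl(\sigma_k(P_v)-\kappa\sigma_l(P_v)\bigr)_+\leq\sigma_k(P_v)-\kappa_t\sigma_l(P_v)\leq Ce^{-\beta(v-u)}+C\varepsilon|\Delta v| . \]
At each point, $\int_0^1\dot v\,e^{-\beta(v-u)}\,dt\leq1/\beta$. So the integral in~\eqref{eqn:lift} is at most $C/\beta+C\,C_\beta\,\varepsilon$. Choose $\beta$ large and then $\varepsilon$ small.
\end{proof}

\subsection{Almost minimizers}

For $\frac m{m+1}<s<1$ define the subcritical functional
\[ \mD(u):=\mL_k(u)-s^{-1}\mL_l(su),\qquad d_s:=\inf_{\mC_k^+}\mD . \]
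It is unchanged when a constant is added to $u$. By~\eqref{eqn:scaling} and Proposition~\ref{prop:nonsharp},
\begin{equation}
\label{eqn:Dlower}
\mD\geq\mL_k-\mL_l\geq-C\qquad\text{on }\mC_k^+ .
\end{equation}
Put $\gamma:=s(m+1)-m\in(0,1)$, so that $sm_l=m+\gamma$.

The following proposition is our substitute for a minimizer. Item (2) is the spectral inequality, item (3) is a one-sided form of the Euler equation, and item (4) is the balancing condition.

\begin{prop}
\label{prop:almost}
Fix $s$ as above. For all small $\delta>0$ there are $v\in\mC_k^+$ and a function $0<\chi\leq1$, both depending on $\delta$, such that as $\delta\to0$:
\begin{enumerate}
\item $\mD(v)\to d_s$;
\item $\mD''(v)[x_a]\geq-o(1)$ for $1\leq a\leq2n+2$;
\item $\int(1-\chi)\,d\mu_{l,sv}\to0$, and everywhere
\[ q(P_v)\frac{e^{mv}}{\mS_k(v)}\geq s^{l+2}\chi\,\frac{e^{(m+\gamma)v}}{\mS_l(sv)}; \]
\item $\int\zeta\,d\mu_{l,sv}(\zeta)\to0$.
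\end{enumerate}
\end{prop}

\begin{proof}
In this proof constants may depend on $s$, but not on $\delta$. Let $r:=1-\gamma/m\in(0,1)$, so that $rm=m-\gamma$. Put
\[ \mH(u):=\mL_k(u)-r^{-1}\mL_k(ru),\qquad\mD_\delta:=(1-\delta)\mD+\delta\mH . \]
By~\eqref{eqn:scaling}, $\mH\geq0$ on $\mC_k^+$. Let $\iota_\delta$ be the infimum of $\mD_\delta$ over $\mC_k^+$. Testing with fixed functions shows that $\limsup_{\delta\to0}\iota_\delta\leq d_s$. Hence, along any family in $\mC_k^+$,
\begin{equation}
\label{eqn:family}
\mD_\delta\leq\iota_\delta+o(1)\quad\text{implies}\quad\mD\to d_s\ \text{ and }\ \delta\mH\to0 .
\end{equation}

Choose $u\in\mC_k^+$ with $\mS_k(u)=1$ and $\mD_\delta(u)\leq\iota_\delta+\delta^3$. By~\eqref{eqn:Dlower}, $N:=\mS_l(su)\leq C$. Apply Proposition~\ref{prop:lift} with $\tau=\delta^3$ and
\[ \kappa[v]=s^{l+2}N^{-1}e^{(\gamma+1)u-v}+\delta w_v \]
to get a path $v_t\in\mC_k^+$. We will show that $v_1$ has the required properties.

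\emph{The energy along the path.} Let $X(t)$, $Y(t)$ and $Z(t)$ be the increments over $[0,t]$ of $\mL_k(v_t)$, $s^{-1}\mL_l(sv_t)$ and $r^{-1}\mL_k(rv_t)$, respectively. Writing $v=v_t$, we have $\mS_l(sv)=Ne^{(m+\gamma)Y}$ and
\begin{gather*}
\dot X=\frac{\int\dot v\,e^{mv}\sigma_k(P_v)}{\mS_k(v)},\qquad
\dot Y=\frac{\int\dot v\,e^{(m+\gamma)v}\sigma_l(P_{sv})}{Ne^{(m+\gamma)Y}},\\
\dot Z=\frac{\int\dot v\,e^{(m-\gamma)v}\sigma_k(P_{rv})}{\mS_k(rv)}.
\end{gather*}
All three are nonnegative. In particular $\mS_k(v)\geq1$, and so $\mS_k(rv)\leq\mS_k(v)^r\leq\mS_k(v)$. By~\eqref{eqn:convex} and Corollary~\ref{cor:cones},
\[ \sigma_l(P_{sv})\geq s^l\sigma_l(P_v),\qquad\sigma_k(P_{rv})\geq c\,w_v^2\,\sigma_l(P_v). \]
Young's inequality and $N\leq C$ give $\delta w_v\leq s^{l+1}(1-s)N^{-1}e^{\gamma v}+C\delta^2e^{-\gamma v}w_v^2$. Since $v\geq u$, it follows that
\[ e^{mv}\kappa[v]\,\sigma_l(P_v)\leq sN^{-1}e^{(m+\gamma)v}\sigma_l(P_{sv})+C\delta^2e^{(m-\gamma)v}\sigma_k(P_{rv}). \]
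Take $\delta$ so small that $C\delta^2\leq\delta$. Combining the last display with~\eqref{eqn:lift} gives
\begin{equation}
\label{eqn:X}
X\leq s\,\frac{e^{(m+\gamma)Y}-1}{m+\gamma}+\delta Z+\delta^3\qquad\text{on }[0,1].
\end{equation}
The increment of $\mD_\delta$ is $X-(1-\delta)Y-\delta Z$. Therefore
\[ -\delta^3\leq\mD_\delta(v_t)-\mD_\delta(u)\leq s\,\frac{e^{(m+\gamma)Y}-1}{m+\gamma}-(1-\delta)Y+\delta^3 . \]
There is a $y_0=y_0(s)>0$ such that, for small $\delta$ and $0\leq Y\leq y_0$, the right-hand side is at most $\delta^3-\frac{1-s}2Y$. Since $Y$ is continuous and $Y(0)=0$, for small $\delta$ it never reaches $y_0$. From now on let $v=v_1$. We have shown that
\begin{equation}
\label{eqn:endpoint}
Y(1)\leq C\delta^3,\qquad\mD_\delta(v)\leq\iota_\delta+2\delta^3 .
\end{equation}
By~\eqref{eqn:family}, this proves (1).

Since $\mH(v)\geq0$, we have $Z(1)\leq X(1)+\mH(u)$. So~\eqref{eqn:X} and~\eqref{eqn:family} give $(1-\delta)X(1)\leq C\delta^3+\delta\mH(u)\to0$. That is, $\mS_k(v)\to1$.

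\emph{Proof of (2).} We have $q(P_v)>\delta w_v$, and $|P_{v+tx_a}-P_v|\leq C|t|w_v$ for $|t|\leq1$. By Lemma~\ref{lem:quotient}(2), $v+tx_a\in\mC_k^+$ for $|t|\leq c\delta$. At $t=c\delta$, \eqref{eqn:endpoint} gives
\[ \mD_\delta(v+tx_a)+\mD_\delta(v-tx_a)-2\mD_\delta(v)\geq-4\delta^3 . \]
By Lemma~\ref{lem:C3} and Taylor's theorem, $\mD_\delta''(v)[x_a]\geq-C\delta$. The same lemma bounds $\mH''(v)[x_a]$, and (2) follows.

\emph{Proof of (3).} Let $\phi=v-u\geq0$ and $\chi:=e^{-2\phi}/\mS_k(v)$. The pointwise inequality follows from $q(P_v)>\kappa[v]$, $\gamma<1$ and $N\leq\mS_l(sv)$. For $0\leq t\leq\frac12$, \eqref{eqn:convex} gives $\sigma_l(P_{s(v-t\phi)})\geq2^{-l}\sigma_l(P_{sv})$. Hence
\begin{align*}
\mS_l(sv)-\mS_l(su)&=(m+\gamma)\int_0^1\!\!\int\phi\,e^{(m+\gamma)(v-t\phi)}\sigma_l(P_{s(v-t\phi)})\,dt\\
&\geq2^{-l}\,\mS_l(sv)\int\bigl(1-e^{-(m+\gamma)\phi/2}\bigr)\,d\mu_{l,sv}.
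\end{align*}
Since $Y(1)\to0$, we get $\int\min(1,\phi)\,d\mu_{l,sv}\to0$. Together with $\mS_k(v)\to1$, this proves (3).

\emph{Proof of (4).} Use the automorphisms~\eqref{eqn:mobius}. Since $\Phi_a$ is an involution, $(sv_a)_a=sv+(1-s)\phi_a$. By the invariance of $\mL_k$ and $\mL_l$, and the convexity of $\mL_l$,
\[ d_s\leq\mD(v_a)=\mL_k(v)-s^{-1}\mL_l\bigl(sv+(1-s)\phi_a\bigr)\leq\mD(v)-\frac{1-s}s\int\phi_a\,d\mu_{l,sv}. \]
Let $z=\int\zeta\,d\mu_{l,sv}$. Since $\phi_a=2\Real(\bar a\cdot\zeta)+O(|a|^2)$, the choice $a=cz$ gives $|z|^2\leq C(\mD(v)-d_s)$. This tends to zero by (1).
\end{proof}

\section{The sharp inequality and the classification of minimizers}
\label{sec:classification}

The following identity plays the role of the commutator formulas in~\cite{CW,FL1}.

\begin{lem}
\label{lem:FL}
If $1\leq j\leq n$ and $u\in\mC_j^+$, then
\[ \sum_{a=1}^{2n+2}\mL_j''(u)[x_a]=n+1-m_j\Bigl|\int\zeta\,d\mu_{j,u}\Bigr|^2-\frac{\mG_j(u)}{\mS_j(u)} . \]
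\end{lem}

\begin{proof}
We have $\sum x_a^2=1$ and $\sum\nabla x_a\otimes\nabla x_a=I$. Sum~\eqref{eqn:second} over $a$, and use $\tr T_{j-1}=j\sigma_{j-1}$ and~\eqref{eqn:G}.
\end{proof}

\begin{prop}
\label{prop:small}
For each $\frac m{m+1}<s<1$ there is a $v\in\mC_k^+$ such that
\[ \mD(v)\leq d_s+(1-s),\qquad\frac{\mG_k(v)}{\mS_k(v)}\leq C(1-s), \]
where $C$ depends only on $n$.
\end{prop}

\begin{proof}
Take $v$ and $\chi$ from Proposition~\ref{prop:almost}. Here $o(1)$ refers to $\delta\to0$ with $s$ fixed, while $c$ and $C$ depend only on $n$. We have $\mD''(v)=\mL_k''(v)-s\mL_l''(sv)$. So Lemma~\ref{lem:FL} and items (2) and (4) give
\begin{equation}
\label{eqn:FLineq}
\frac{\mG_k(v)}{\mS_k(v)}\leq s\,\frac{\mG_l(sv)}{\mS_l(sv)}+(n+1)(1-s)+o(1).
\end{equation}

Write $Q=Q(\nabla v)$. Then $P_{sv}=sP_v+(1-s)(I+sQ)$ and
\[ s\,\mG_l(sv)=s^3\int e^{(m+\gamma)v}\lp T_{l-1}(P_{sv}),Q\rp . \]
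Corollary~\ref{cor:cones} gives two bounds for the integrand:
\begin{align}
\label{eqn:bound1}\lp T_{l-1}(P_{sv}),Q\rp&\leq\frac l{s(1-s)}\sigma_l(P_{sv}),\\
\label{eqn:bound2}\lp T_{l-1}(P_{sv}),Q\rp&\leq s^{l-1}\lp T_{l-1}(P_v),Q\rp+C(1-s)W_l(sv).
\end{align}
The first holds because $P_{sv}-s(1-s)Q\in\Gamma_l$. The second is trivial if $l=1$. If $l\geq2$, replace $P_{sv}$ by $sP_v$ in one slot of the polarization at a time. Each replacement costs at most $C(1-s)w_v^4\,\sigma_{l-2}(P_{sv})$, and $w_v\leq2w_{sv}$ because $s>\frac12$.

Split the integral using $1=(1-\chi)+\chi$. Apply~\eqref{eqn:bound1} to the first part and~\eqref{eqn:bound2} to the second. By item (3) and Lemma~\ref{lem:coercive},
\[ s\,\frac{\mG_l(sv)}{\mS_l(sv)}\leq\frac1{\mS_k(v)}\int e^{mv}q(P_v)\lp T_{k-2}(P_v),Q\rp+C(1-s)+o(1). \]
By Lemma~\ref{lem:quotient}(3), the first term on the right is at most $(1-c)\mG_k(v)/\mS_k(v)$. Insert this into~\eqref{eqn:FLineq} and take $\delta$ small, using also item (1).
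\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=1$ is the theorem of Jerison and Lee. Let $k\geq2$, and suppose first that $l=k-1$.

\emph{The inequality on $\mC_k^+$.} Let $v$ be given by Proposition~\ref{prop:small}, normalized by $\mS_k(v)=1$. As $s\to1$ we have $\mG_k(v)\to0$, so $\mL_l(v)\to0$ by Proposition~\ref{prop:nonsharp}. By~\eqref{eqn:Dlower},
\[ d_s\geq\mD(v)-(1-s)\geq-\mL_l(v)-(1-s)\to0 . \]
Hence every $u\in\mC_k^+$ satisfies
\[ \mL_k(u)-\mL_l(u)=\lim_{s\to1}\bigl(\mL_k(u)-s^{-1}\mL_l(su)\bigr)\geq\liminf_{s\to1}d_s\geq0 . \]

\emph{The inequality on $\mC_{k-1}$.} Let $u\in\mC_l^+$, and apply Proposition~\ref{prop:lift} with $\alpha=\delta=0$. Then $v_1\in\mC_k^+$. The first variation formula gives $\mS_l(v_1)\geq\mS_l(u)$ and $\mS_k(v_1)\leq\mS_k(u)+m\tau$. Therefore
\[ \mS_k(u)+m\tau\geq\mS_l(u)^{\frac m{m+1}} . \]
Let $\tau\to0$. For $u\in\mC_l$, apply the result to $su\in\mC_l^+$ and let $s\to1$.

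The sets $\mC_j$ decrease with $j$. So every $u\in\mC_{k-1}$ satisfies
\[ 0<\mS_0(u)^{1/m_0}\leq\mS_1(u)^{1/m_1}\leq\dotsb\leq\mS_k(u)^{1/m_k}. \]
This proves~\eqref{eqn:main} for every lower index. Equality for any lower index forces equality in the last step of the chain. Hence it suffices to treat the equality case for $l=k-1$.

\emph{Equality.} Standard contact forms give equality, by invariance. Conversely, suppose that $u\in\mC_l$ gives equality, so that $u$ minimizes $\mL_k-\mL_l$ on $\mC_l$. Let $O$ be the open set of points where $P_u\in\Gamma_l$. It is nonempty, because $P_u\geq I$ at a maximum of $u$. Small variations with compact support in $O$ remain in $\mC_l$. Hence
\begin{equation}
\label{eqn:euler}
q(P_u)=e^u\,\mS_k(u)/\mS_l(u)\qquad\text{on }O .
\end{equation}
By Lemma~\ref{lem:quotient}(2), there is a $t>0$ such that $P_u-tI\in\Gamma_k$ throughout $O$. So $O$ is also closed. Thus $u\in\mC_k^+$, \eqref{eqn:euler} holds everywhere, and $\mu_{k,u}=\mu_{l,u}$.

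Every probability measure with an integrable density on the sphere can be moved by a CR automorphism to one with center of mass zero~\cite[Lemma~B.1]{FL1}. We may therefore assume that $\int\zeta\,d\mu_{k,u}=0$. The second variation of $\mL_k-\mL_l$ at $u$ is nonnegative. Lemma~\ref{lem:FL}, followed by~\eqref{eqn:euler} and Lemma~\ref{lem:quotient}(3), gives
\[ \frac{\mG_k(u)}{\mS_k(u)}\leq\frac{\mG_l(u)}{\mS_l(u)}\leq(1-c)\frac{\mG_k(u)}{\mS_k(u)} . \]
So $\mG_k(u)=0$, and $\nabla u=0$ by~\eqref{eqn:TQ}. Since $H$ is bracket generating, $u$ is constant.
\end{proof}

Corollary~\ref{cor:k2} is the case $(k,l)=(2,0)$, by~\eqref{eqn:sigma2}.

\begin{remark}
\label{rk:sign}
The sign assumption in Corollary~\ref{cor:k2} cannot be dropped. We adapt a Riemannian example from~\cite{GWW}. Let $u=-\frac12\tau x_1^2$, $y=\sqrt\tau\,x_1$ and $\xi=\nabla x_1$. Then $P_u=\tau\bigl(\xi\otimes\xi-y^2Q(\xi)\bigr)+(1-y^2)I$, and~\eqref{eqn:minors} gives
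\[ \sigma_2\bigl(\xi\otimes\xi-y^2Q(\xi)\bigr)=\frac{n+2}{16n(n+1)}|\xi|^4\bigl((n-1)y^4-4y^2\bigr). \]
The last factor has negative integral against $e^{-(n-1)y^2/2}\,dy$. By Laplace's method, $\tau^{-3/2}\mS_2(u)$ tends to a negative limit as $\tau\to\infty$.
\end{remark}

\end{document}
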